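\documentclass{amsart}
\usepackage{latexsym}
\usepackage{amssymb}

\newtheorem{THM}{Theorem}
\newtheorem{Lem}[THM]{Lemma}
\newtheorem{Prop}[THM]{Proposition}
\newtheorem{Cor}[THM]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{\mathbf{m}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Liouville property of minimal hypersurfaces]{Coupling and the Liouville property of embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a properly embedded minimal hypersurface in $\R^{n+1}$, $3\le n\le 6$, with Euclidean volume growth has no non-constant positive harmonic function unless it lies in a slab. This fails for every $n\ge7$. We also prove a uniform Harnack inequality for $2\le n\le6$, and a Liouville theorem in all dimensions which contains that of Bombieri and Giusti. No stability, curvature bound or topological hypothesis is assumed. The main tool is a coupling of two Brownian motions running at different speeds.
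\end{abstract}

\maketitle

\section{Introduction}

All minimal hypersurfaces in this paper are smooth, embedded and $n$-dimensional, but not necessarily connected. A properly embedded one, $M\subset\R^{n+1}$, has \emph{Euclidean volume growth} if its area in the ball of radius $R$ is $O(R^n)$. We call it \emph{Liouville} if every positive harmonic function on it is constant. Sullivan asked whether connected, properly embedded minimal surfaces in $\R^3$ are Liouville (see~\cite{CKMR}). For $n\ge3$ there is an obvious obstruction: a non-flat $M$ can lie in a slab, as the catenoid does, and then a coordinate function is bounded.

We prove that, for $3\le n\le6$ and Euclidean volume growth, this is the only obstruction (Theorem~\ref{T:slab}). Thus any non-constant positive harmonic function forces a linear function to be bounded on $M$. The range of dimensions is sharp. In every dimension $n\ge3$, we show that such an $M$ is Liouville unless each of its tangent cones at infinity is a stable cone of multiplicity at least two (Theorem~\ref{T:cones}). There is also a local version, which includes surfaces in $\R^3$. For $2\le n\le6$, an area bound gives a uniform Harnack inequality unless the hypersurface is nearly planar at a comparable scale (Theorem~\ref{T:harnack}). We do not address Sullivan's question for faster volume growth.

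Neel introduced an extrinsic coupling of Brownian motions on minimal surfaces in $\R^3$. With it he ruled out non-constant bounded harmonic functions on properly embedded surfaces of bounded curvature~\cite{Neel1}, and proved that non-planar minimal graphs are parabolic~\cite{Neel2}. In higher dimensions, the basic result is the Harnack inequality of Bombieri and Giusti~\cite{BG} for area-minimizing boundaries. Their proof rests on a Poincar\'e inequality which fails without the minimizing property. Recently, Colding and Minicozzi proved a Liouville theorem for slowly growing harmonic functions on minimal disks of quadratic area growth~\cite{CM2}. They also showed that proper minimal submanifolds in a slab have Euclidean volume growth~\cite{CM1}. Combined with Theorem~\ref{T:slab}, this says that, for $3\le n\le6$, a properly embedded minimal hypersurface other than a hyperplane lies in a slab if and only if it has Euclidean volume growth and is not Liouville.

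Our argument has three parts. First, a non-constant positive harmonic function has a level set of small capacity. We span this level set by a stable hypersurface $S$ which does not cross $M$, following the idea behind the strong halfspace theorem~\cite{HM}. Second, the coupling shows that $M$ must follow $S$ at infinity. Third, it shows that the small boundary of $S$ does not interfere with the regularity theory of stable hypersurfaces.

\section{A coupling with two speeds}

Under the coupling of~\cite{Neel1}, the distance $r$ between the two particles is dominated by a time-changed two-dimensional Bessel process. This makes $\log r$ a local supermartingale, but we need a function which is bounded below. We obtain a small positive power of $r$ by letting the particles run at different speeds, which does not affect harmonic functions. Only the generator of the coupling is needed, in the manner of Ishii and Lions~\cite{IL}. For related uses of the distance between minimal hypersurfaces, see~\cite{Ilmanen} and~\cite[\S5]{CM3}. Fix $\alpha=1/(32n^2)$.

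\begin{Lem}\label{L:alg}
Let $T,T'$ be $n$-dimensional subspaces of $\R^{n+1}$, let $e$ be a unit vector, and put $Q=I-(2-\alpha)e\otimes e$. There are orthonormal bases $v_i$ of $T$ and $v_i'$ of $T'$, and a number $q>0$, such that
\[
\sum_{i=1}^n\langle Q(v_i-qv_i'),v_i-qv_i'\rangle\le0 .
\]
\end{Lem}

\emph{Proof:} Let $a,b>0$ be the traces of $Q$ on $T,T'$. Let $c$ be the maximum of $\sum\langle Qv_i,v_i'\rangle$ over orthonormal bases, that is, the sum of the singular values of the form $Q$ on $T\times T'$. It suffices to prove $c^2\ge ab$ and take $q=\sqrt{a/b}$.

Choose unit normals $\nu,\nu'$ making angles $\theta,\theta'\in[0,\pi/2]$ with $e$. Put $\kappa=1-\alpha$, $p=\cos\theta\cos\theta'$, $s=\sin\theta\sin\theta'$ and $k=\nu\cdot\nu'\le p+s\le1$. Then $a=n-1+\cos^2\theta-\kappa\sin^2\theta$, and similarly for $b$. Splitting off $n-2$ directions orthogonal to $e,\nu,\nu'$ leaves a $2\times2$ matrix $K$ with $(c-n+2)^2=|K|^2+2|\det K|$, where
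\begin{align*}
|K|^2&=\kappa^2+(1-\kappa^2)(\cos^2\theta+\cos^2\theta')+\big(k-(1+\kappa)p\big)^2,\\
|\det K|&=|(1+\kappa)p-\kappa k|.
\end{align*}

Suppose first that $\cos(\theta+\theta')=p-s\ge-1/(4n)$. Then $s\le\kappa$, so the expression $|K|^2+2((1+\kappa)p-\kappa k)$ is non-increasing in $k\le p+s$. Its value at $k=p+s$ is $(1+p-\kappa s)^2$. Hence $c\ge n-1+p-\kappa s$. Writing $\sigma=(\theta+\theta')/2$ and $\delta=(\theta-\theta')/2$, we compute
\[
(n-1+p-\kappa s)^2-ab=4\sin^2\delta\,\big[(n-1)(\kappa\cos^2\sigma-\sin^2\sigma)+\kappa\cos^2\delta\big].
\]
The bracket is at least $-\frac14-n\alpha+\frac\kappa2>0$.

Suppose instead that $p-s<-1/(4n)$. At $\kappa=1$ the same formulas give $c\ge n-1$ and $(a+b)/2=n-1+(p-s)(p+s)\le n-1-2\alpha$. Passing to $\kappa=1-\alpha$ changes each of $a,b,c$ by at most $\alpha$. Thus $c\ge(a+b)/2\ge\sqrt{ab}$. $\Box$

\medskip
For a minimal hypersurface $N$, not necessarily closed, write $\partial N=\overline N\setminus N$. Balls $B_R$ are centered at the origin unless a center is given.

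\begin{Prop}\label{P:couple}
Let $N,N'$ be minimal hypersurfaces such that $N\cap N'$ is open in $N$. Let $U\ge0$ be smooth on $\R^{n+1}$ and superharmonic on $N'$. Suppose $\lambda>0$, $0<L\le\infty$, and $U\ge1$ on $\partial N'\cap B_{L+\lambda^{-1/\alpha}}$. Then
\[
D(x)=\min\Big\{1,\ \inf_{y\in N'}\big(\lambda|x-y|^\alpha+U(y)\big)\Big\}
\]
is superharmonic on $N\cap B_L$.
\end{Prop}

\emph{Proof:} Since $D$ is continuous, it suffices to show that $\Delta\psi(x)\le0$ whenever $\psi\in C^2(N)$ touches $D$ from below at $x$. This is clear if $D(x)=1$. Otherwise the infimum is attained at some $y\in\overline{N'}$ with $U(y)<1$ and $|x-y|<\lambda^{-1/\alpha}$, so $y\in N'$. If $y=x$, then $N$ and $N'$ agree near $x$ and $\psi$ touches $U$ from below, which gives the claim.

If $r=|x-y|>0$, then $\lambda|x-y|^\alpha+U(y)-\psi(x)$ has a local minimum on $N\times N'$. Apply Lemma~\ref{L:alg} with $e=(x-y)/r$, and add the second derivatives along the geodesics with velocities $(v_i,qv_i')$. The terms involving second fundamental forms sum to zero by minimality. What remains is
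\[
\Delta\psi(x)\le q^2\Delta U(y)+\lambda\alpha r^{\alpha-2}\sum_i\langle Q(v_i-qv_i'),v_i-qv_i'\rangle\le0.\quad\Box
\]

\section{The coupling on hypersurfaces with small boundary}

From now on $n\ge3$ unless we say otherwise. We write $|X|$ for the $n$-dimensional measure of a set $X$, and $\omega_n$ for the volume of the unit ball in $\R^n$. A \emph{piece} is a minimal hypersurface $N$ with $|N\cap B_r(x)|\le\Lambda r^n$ for all balls. Constants $C$ depend on $n$ and $\Lambda$. Standard facts about varifolds and minimizing boundaries can be found in~\cite{Simon}.

Let $g\ge0$ be continuous on $N$ and vanish near $\partial N\cap B_R(x)$. The monotonicity formula gives the following two statements.
\begin{itemize}
\item[(M1)] If $g$ is subharmonic, then $r^{-n}\int_{B_r(x)}g$ is non-decreasing for $r\le R$. It is at least $\omega_ng(x)$ if $x\in N$.
\item[(M2)] If $g$ is locally Lipschitz and $x\in N$, then
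\[
\omega_ng(x)\le R^{-n}\int_{B_R(x)}g+C\int_{B_R(x)}|\nabla g(y)|\,|x-y|^{1-n}\,dy .
\]
\end{itemize}

Let $k_\delta(x)=(|x|^2+\delta^2)^{1-n/2}$. A \emph{potential} is a finite sum $U$ of functions $k_\delta*\sigma$, where $\delta>0$ and $\sigma$ is a finite positive measure of compact support. We write $\mass(U)$ for the total mass of these measures. The Hessian of $k_\delta$ has non-positive trace on every hyperplane, so potentials are superharmonic on every minimal hypersurface. For compact $K$, set
\[
\cp K=\inf\{\mass(U): U>1\text{ on }K\}.
\]
This is subadditive, and it vanishes if $\mathcal H^{n-2}(K)=0$.

The \emph{cutoff} of $U$ is the subharmonic function $\phi=(1-U)_+^3$. On any piece,
\begin{equation}\label{E:pot}
R^{-2}\int_{B_R}U+R^{-1}\int_{B_R}|\nabla U|\le C\mass(U),\qquad \int_{B_R}|\nabla\phi|^2\le C\mass(U),
\end{equation}
where for the second bound we assume $U>1$ on $\partial N\cap B_{2R}$. The first bound follows from the area bound. The second follows from the first and from $\int\zeta\phi\Delta\phi\ge0$, where $\zeta$ is a standard cutoff in $B_{2R}$.

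\begin{Lem}\label{L:cap}
Let $N$ be a piece, and let $g:N\to[0,1]$ be locally Lipschitz and vanish near $\partial N\cap B_{2R}$. Suppose $\int_{B_{2R}}g\le\omega_nR^n/2$. Then every compact $K\subset\{g=1\}\cap\overline{B_R}$ satisfies
\[
|K|\le CR\int_{B_{2R}}|\nabla g|,\qquad \cp K\le C\int_{B_{2R}}|\nabla g|^2 .
\]
The second bound is achieved by a potential whose measure is supported on $K$.
\end{Lem}

\emph{Proof:} By (M2), $1\le C\int_{B_{2R}}|\nabla g(y)||x-y|^{1-n}dy$ for $x\in K$. Integrating over $K$ gives the first bound. The area bound gives
\[
\int_N|x-y|^{1-n}|x'-y|^{1-n}\,dy\le C|x-x'|^{2-n}.
\]
Put $I_\delta(\sigma)=\int k_\delta*\sigma\,d\sigma$. By Cauchy--Schwarz, every probability measure $\sigma$ on $K$ satisfies $1\le CI_0(\sigma)\int_{B_{2R}}|\nabla g|^2$.

Let $\sigma_\delta$ minimize $I_\delta$ among such measures. Varying it toward point masses shows that $k_\delta*\sigma_\delta\ge I_\delta(\sigma_\delta)$ on $K$. Passing to a weak limit shows that $\liminf_{\delta\to0}I_\delta(\sigma_\delta)\ge\inf I_0$. So we may take $U=2k_\delta*\sigma_\delta/I_\delta(\sigma_\delta)$ with $\delta$ small. $\Box$

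\medskip
A sequence of pieces $N_j$ with a common $\Lambda$ is \emph{admissible} if $\cp(\partial N_j\cap\overline{B_L})\to0$ for every $L$. We can then choose $L_j\to\infty$ and potentials $U_j$ with $\mass(U_j)\to0$ and $U_j>2$ on $\partial N_j\cap B_{L_j}$. Denote their cutoffs by $\phi_j$.

A subsequence of $N_j$ converges to a stationary integral varifold. Indeed, by~\eqref{E:pot} and the coarea formula, for each $L$ there are $s_j\in(1/2,1)$ such that $N_j\cap\{U_j<s_j\}$ has first variation $o(1)$ in $B_L$. The part removed has area $o(1)$ there, and Allard's compactness theorem applies.

\begin{Lem}\label{L:follow}
Let $N_j,N_j'$ be admissible sequences with limits $V,V'$, and suppose $N_j\cap N_j'$ is open in $N_j$. If $V$ is a cone with vertex $0$ and $0\in\spt V'$, then $\spt V\subset\spt V'$.
\end{Lem}

\emph{Proof:} Choose $U_j$ to serve both sequences, and define $D_j$ by Proposition~\ref{P:couple} with $\lambda=1$. By~\eqref{E:pot}, every point of $\spt V'$ is a limit of points $y_j\in N_j'$ with $U_j(y_j)\to0$. Conversely, a limit of points $y_j\in N_j'$ with $U_j(y_j)\le1$ lies in $\spt V'$, by (M1) applied to $(2-U_j)_+$. The $D_j$ are equicontinuous, so they converge locally uniformly to $D=\min\{1,\dist(\cdot,\spt V')^\alpha\}$.

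For $0\le\zeta\in C_c^\infty(\R^{n+1})$ and large $j$, we have $\int_{N_j}D_j\Delta(\zeta\phi_j)\le0$. We drop the non-negative term $D_j\zeta\Delta\phi_j$ and use~\eqref{E:pot} to obtain
\[
\int D(x)\,\dv_T\nabla\zeta(x)\,dV(x,T)\le0 .
\]
For radial $\zeta$, the divergence on the cone $V$ is $\zeta''+(n-1)\zeta'/r$. Therefore the spherical means of $D$ on $V$ define a radial superharmonic function on $\R^n$. It is continuous, non-negative and zero at the origin, so it vanishes identically. $\Box$

\medskip
A piece is \emph{stable} if it is two-sided and $\int|A|^2\xi^2\le\int|\nabla\xi|^2$ for all compactly supported $\xi$, where $A$ is the second fundamental form. For fixed $\Lambda$, let $\mathcal S$ be the set of limits of admissible sequences of stable pieces. It is closed under translations, dilations and varifold limits.

\begin{Prop}\label{P:reg}
Each $V\in\mathcal S$ satisfies the stability inequality on its regular part. Its singular set has dimension at most $n-7$, and is empty if $n\le6$.
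\end{Prop}

\emph{Proof:} By Wickramasekera's theorem~\cite{Wic}, the second assertion holds for any stationary integral varifold of codimension one which satisfies the first, provided no tangent cone is supported on three or more half-hyperplanes with a common boundary. We check these two conditions.

Let $N_j\to V$. By stability and~\eqref{E:pot}, the measures $\phi_j^2|A|^2\,d\mathcal H^n$ on $N_j$ subconverge to a Radon measure $\mu$ with $\int\zeta^2d\mu\le\int|\nabla^V\zeta|^2dV$. Let $\Pi$ denote the projection onto the tangent space, so $|\nabla\Pi|^2=2|A|^2$. Let $X$ be a smooth tensor field with compact support disjoint from the singular set of $V$. Integration by parts gives $\int_{N_j}\phi_j\langle\nabla\Pi,X\rangle\to\int\langle\nabla\Pi,X\rangle\,dV$. By duality, $|A|^2\|V\|\le\mu$ on the regular part. This proves the stability inequality.

Now suppose that some $V\in\mathcal S$ consists of three or more half-hyperplanes with a common boundary. At $\mathcal H^{n-1}$-almost every point $x$ of that boundary, $r^{2-n}\mu(B_r(x))\to0$. After rescaling about such a point and passing to a diagonal sequence, we may assume that $\int_{B_L}\phi_j^2|A|^2\to0$ for every $L$.

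Let $\Pi_1\ne\Pi_2$ be two tangent planes of $V$. Choose $\delta>0$ so that distinct tangent planes of $V$ are at least $10\delta$ apart. The pieces $N_j^i=N_j\cap\{|\Pi-\Pi_i|<\delta\}$, $i=1,2$, are disjoint, and converge to non-zero cones $V^i$ supported in $\Pi_i$. They are admissible. Indeed, in a fixed ball, $\partial N_j^i$ lies in $\{2U_j>1\}\cup\{g_j=1\}$, where
\[
g_j=\min\{1,8\phi_j\}\,\Big(1-\frac2\delta\,\big||\Pi-\Pi_i|-\delta\big|\Big)_+ .
\]
Both $\int g_j$ and $\int|\nabla g_j|^2$ tend to zero locally, so Lemma~\ref{L:cap} applies. Lemma~\ref{L:follow} now gives $\spt V^1\subset\spt V^2$, which is absurd. $\Box$

\medskip
Next we construct the stable pieces that we will use.

\begin{Prop}\label{P:sep}
Let $M$ be a piece which is properly embedded in $B_L$, $L\le\infty$. Let $t$ be a regular value of $f\in C^\infty(M)$, and put $\Gamma=\{f=t\}$, $M_0=\{f<t\}$ and $M_1=\{f>t\}$. There is a stable piece $S\subset B_L$, with area constant $C$, such that:
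\begin{itemize}
\item[(i)] $(\partial S\cap B_L)\setminus\Gamma$ has dimension at most $n-7$, and is empty if $n\le6$;
\item[(ii)] $S\cap M$ is open in $M$;
\item[(iii)] $\min\{|M_0\cap B_r|,|M_1\cap B_r|\}\le C|S\cap B_{2r}|$ whenever $2r<L$.
\end{itemize}
\end{Prop}

\emph{Proof:} Write $B_L\setminus M$ as the union of disjoint open sets $W^+$ and $W^-$, each with boundary $M$ in $B_L$. For $W=W^\pm$, choose $E=E^\pm\subset W$ so that the mod $2$ chain $T=\partial E+M_1$ minimizes mass under compactly supported changes of $E$ within $W$. To find it, minimize among subsets of $W\cap B_\rho$ and let $\rho\uparrow L$. Comparison with $E\setminus B_r(x)$ bounds the mass in $B_r(x)$ by $Cr^n$, which supplies compactness.

In $W$, the chain $T$ is a locally minimizing boundary. Near $x\in M\setminus\Gamma$, it is the boundary of a set $F$, equal to $E$ or $W\setminus E$, which minimizes perimeter among subsets of $W$. In a small ball $W$ itself minimizes perimeter, so intersecting a competitor with $W$ does not increase perimeter. Thus $F$ minimizes without constraint. If $x\in\spt T$, then the tangent cones of $T$ at $x$ lie in a halfspace. Hence $T$ is regular at $x$, and it agrees with $M$ nearby by the maximum principle.

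Let $S^\pm$ be the regular part of $\spt T\setminus\Gamma$, and let $S=S^+\cup S^-$. Each component of $S$ either lies in $W^\pm$, where it is stable, or is a component of $M\setminus\Gamma$. In the latter case it minimizes on one side, which gives the stability inequality for $\xi\ge0$ and hence for all $\xi$. We have proved (ii), and (i) follows from the regularity of minimizing boundaries.

For (iii), let $G=E^+\cup E^-$. Its perimeter measure is at most twice the area measure of $S$. Up to null sets, $G$ contains a neighborhood of each point of $M_1\setminus S$, and misses a neighborhood of each point of $M_0\setminus S$. We may assume that $r^{-n}|S\cap B_{2r}|$ is small. By the relative isoperimetric inequality, either $G$ or its complement, say $G$, then fills less than half of every $B_r(x)$ with $x\in B_r$. Each $x\in(M_1\setminus S)\cap B_r$ is thus the center of a ball $B_\rho(x)$, $\rho<r$, of which $G$ fills exactly half. For this ball, $\rho^n\le C|S\cap B_\rho(x)|$. The Vitali covering lemma and the area bound for $M$ give $|M_1\cap B_r|\le C|S\cap B_{2r}|$. $\Box$

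\section{Tangent cones and the Harnack inequality}

By a \emph{stable cone} we mean a multiplicity-one stationary cone of codimension one that has the properties listed in Proposition~\ref{P:reg}. For $n\le6$ it is smooth, and so it is a hyperplane.

\begin{Prop}\label{P:main}
Let $M_j$ be pieces with a common $\Lambda$, properly embedded in balls $B_{L_j}$ with $L_j\to\infty$, and converging to a cone $V$ with vertex $0$. Let $f_j:M_j\to[0,1]$ be smooth, with $\int_{B_L}|\nabla f_j|^2\to0$ for every $L$. Suppose that, for some $R$, the distribution of $f_j$ on $M_j\cap B_R$ converges to a measure with at least two points in its support. Then $V$ is a stable cone taken with multiplicity at least two.
\end{Prop}

\emph{Proof:} We pass to subsequences freely. Choose $t$ strictly between two points of that support. We can arrange that $t$ is a regular value of every $f_j$, and is not an atom of the limiting distribution of $f_j$ on any ball. Lemma~\ref{L:cap}, with $g=(1-|f_j-t|/\delta)_+$ and $\delta=\delta(L)$ small, gives $\cp(\{f_j=t\}\cap\overline{B_L})\to0$. By (i), the pieces $S_j$ of Proposition~\ref{P:sep} are admissible. Let $V'\in\mathcal S$ be their limit.

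For Lipschitz $\chi\ge0$, the varifolds $M_j$ with weight $\chi(f_j)$ converge to a stationary varifold dominated by a multiple of $V$. The position vector is tangent to this limit, so its mass in $B_r$ is proportional to $r^n$. Hence, for each $r>0$, both $\{f_j<t\}$ and $\{f_j>t\}$ have area bounded below in $B_r$ for large $j$. By (iii), $0\in\spt V'$, and Lemma~\ref{L:follow} gives $\spt V\subset\spt V'$.

Since $V$ is a cone, it is also supported in a tangent cone $\mathbf C\in\mathcal S$ of $V'$ at $0$. A stationary hypersurface with connected support and $\mathcal H^{n-2}$-null singular set has connected regular part~\cite[Theorem~A]{Ilmanen}. By the constancy theorem, $V$ is therefore an integer multiple of $\spt\mathbf C$. If the multiplicity were one, Allard's regularity theorem would give smooth convergence along the connected regular part. Then $f_j$ would converge in measure to a constant, contrary to hypothesis. $\Box$

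\medskip
We pass from estimates in measure to pointwise estimates by the method of~\cite{BG}.

\begin{Lem}\label{L:BG}
Let $M$ be a piece with $\partial M\cap B_8=\emptyset$, and let $h>0$ be harmonic on $M$. If $|\{|\log h|>\tau\}\cap B_4|\le\omega_n$, then $|\log h|\le C(n,\Lambda,\tau)$ on $M\cap B_1$.
\end{Lem}

\emph{Proof:} Let $w=\pm\log h$, and allow constants to depend on $\tau$. Since $\Delta\log h=-|\nabla\log h|^2$, we have $\int_{B_4}|\nabla w|^2\le C$. Lemma~\ref{L:cap}, with $g=\min\{1,(w-\tau)_+/s\}$, gives $|\{w\ge\tau+s\}\cap B_2|\le C/s$. Moser iteration with the Sobolev inequality of~\cite{MS} gives
\[
\sup_{B_\rho}e^{pw}\le C(\rho'-\rho)^{-C}\int_{B_{\rho'}}e^{pw}\qquad(1\le\rho<\rho'\le2),
\]
uniformly in $0<p\le1$. If $\Phi=\sup_{B_{\rho'}}w$ is large, take $p=2\log\Phi/\Phi$. Splitting the integral at $w=\Phi/2$ bounds it by $C\Phi$. It follows that
\[
\sup_{B_\rho}w_+\le\tfrac34\sup_{B_{\rho'}}w_++C(\rho'-\rho)^{-C},
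\]
and iteration finishes the proof. $\Box$

\begin{THM}\label{T:cones}
Let $n\ge3$, and let $M\subset\R^{n+1}$ be a properly embedded minimal hypersurface with Euclidean volume growth. If $M$ is not Liouville, then every tangent cone of $M$ at infinity is a stable cone taken with multiplicity at least two.
\end{THM}

\emph{Proof:} By monotonicity, $M$ is a piece. Let $h$ be harmonic and non-constant with $\inf h=1$, and put $f=1/h$. Then $0<f\le1$ and $\Delta f\ge|\nabla f|^2$. Testing against $k_1$ times a cutoff in a large ball gives $\int_Mk_1|\nabla f|^2<\infty$. Consequently
\begin{equation}\label{E:energy}
\sum_{k\ge0}\mathcal E(2^k)<\infty,\qquad\text{where}\quad\mathcal E(R)=R^{2-n}\int_{B_R}|\nabla f|^2 .
\end{equation}

Let $\mu_R$ be $R^{-n}$ times the distribution of $f$ on $M\cap B_R$. By (M1), $\int\chi\,d\mu_R$ is monotone in $R$ for every convex increasing $\chi\ge0$. Thus $\mu_R$ converges to a measure $\mu$. Applying (M1) to $(f-s)_+$ shows that $1\in\spt\mu$.

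If $\mu$ were concentrated at $1$, then Lemma~\ref{L:BG} at large scales would show that $h$ is bounded. Then (M1) applied to $h-1$ would give $h\equiv1$. So $\spt\mu$ has at least two points, and Proposition~\ref{P:main} applies to every convergent sequence $M/R_j$ with $R_j\to\infty$. $\Box$

\medskip
Tangent cones of an area-minimizing boundary have multiplicity one, so this contains the Liouville theorem of~\cite{BG}. Here is the local version.

\begin{THM}\label{T:harnack}
Given $2\le n\le6$ and $\Lambda,\eps>0$, there is $K>1$ with the following property. Let $M$ be a minimal hypersurface properly embedded in $B_K\subset\R^{n+1}$, with $|M|\le\Lambda K^n$. Suppose that for no $r\in[1,K]$ does $M\cap B_r$ lie within distance $\eps r$ of a hyperplane. Then every positive harmonic function $h$ on $M$ satisfies
\[
\sup_{M\cap B_1}h\le K\inf_{M\cap B_1}h .
\]
\end{THM}

\emph{Proof:} Suppose $M_j,h_j$ are counterexamples with $K=j$. The area ratios are monotone and bounded. So there are $L_j\to\infty$ and $r_j$, with $L_j\le r_j\le j/(3L_j)$, such that the area ratio changes by $o(1)$ between the radii $r_j/L_j$ and $L_jr_j$. Replace $M_j$ by $(M_j/r_j)\cap B_{L_j}$. These are pieces with a common area constant, and a subsequence converges to a cone $V$. The supports converge locally in Hausdorff distance, so $V$ is not supported in a hyperplane. If $n=2$, we now take products with $\R$ and continue with $n=3$.

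Normalize $\log h_j$ to have median $0$ on $M_j\cap B_4$. Its oscillation on $M_j\cap B_1$ tends to infinity. By Lemma~\ref{L:BG}, there are $\tau_j\to\infty$ with $|\{|\log h_j|>\tau_j\}\cap B_4|>\omega_n$. Put $f_j=\frac12+\frac12\tanh(\tau_j^{-1}\log h_j)$. The energy of $\log h_j$ is locally bounded, so that of $f_j$ tends to zero locally. The limiting distribution of $f_j$ on $B_4$ has median $1/2$ and is not concentrated there. Proposition~\ref{P:main} says that $V$ is supported in a hyperplane, a contradiction. $\Box$

\begin{Cor}\label{C:growth}
Let $2\le n\le6$, and let $M\subset\R^{n+1}$ be a properly embedded minimal hypersurface with Euclidean volume growth. Suppose no tangent cone at infinity is supported in a hyperplane. Then there is $\beta>0$ such that every harmonic function with $h\ge-C(1+|x|)^\beta$ is constant.
\end{Cor}

\emph{Proof:} By compactness, Theorem~\ref{T:harnack} applies with one $K$ at all large scales. It first gives $|h|=O(|x|^\beta)$. It also shows that the oscillation of $h$ on $B_R$ is at most $\frac{K-1}{K+1}$ times its oscillation on $B_{KR}$. Choose $\beta$ with $K^\beta<\frac{K+1}{K-1}$. $\Box$

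\section{The slab theorem}

For $n\le6$, Theorem~\ref{T:cones} says that a non-Liouville $M$ is within $o(R)$ of a hyperplane in $B_R$, where the hyperplane may depend on $R$. We now improve this to a bounded distance from one hyperplane.

\begin{THM}\label{T:slab}
Let $3\le n\le6$, and let $M\subset\R^{n+1}$ be a non-empty, properly embedded minimal hypersurface with Euclidean volume growth which is not a hyperplane. The following are equivalent:
\begin{itemize}
\item[(a)] $M$ has a non-constant positive harmonic function;
\item[(b)] $M$ has a non-constant bounded harmonic function;
\item[(c)] $M$ lies between two parallel hyperplanes.
\end{itemize}
\end{THM}

\emph{Proof:} Clearly (c) implies (b), and (b) implies (a). Assume (a), and translate so that $0\in M$. Take $f,\mathcal E,\mu$ from the proof of Theorem~\ref{T:cones}. Fix a regular value $t$ of $f$ which is not an atom of $\mu$ and lies strictly between two points of $\spt\mu$. Let $\Gamma$ and $S$ be given by Proposition~\ref{P:sep} with $L=\infty$. Then $\partial S\subset\Gamma$, and $Y=M\cup S$ is closed. Constants may now depend on $M$, $f$ and $t$. For an affine function $\ell$ on $\R^{n+1}$, write $\|\ell\|_r=\sup_{Y\cap B_r}|\ell|$.

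\smallskip
\emph{Step 1: $Y$ is asymptotically flat.} Apply Lemma~\ref{L:cap} to $(1-|f-t|/\delta)_+$ with $\delta$ small. For large $R$ it gives
\begin{equation}\label{E:thin}
\cp(\Gamma\cap\overline{B_R})\le CR^{n-2}\mathcal E(2R).
\end{equation}
For large $k$, it also gives a potential $U_k$ exceeding $1$ on $\Gamma\cap\{2^{k-1}\le|x|\le2^k\}$, with measure supported on that set and of mass at most $C2^{k(n-2)}\mathcal E(2^{k+1})$. Add these, together with one potential for the remaining compact part of $\Gamma$. By~\eqref{E:pot} and~\eqref{E:energy}, the sum $U$ is smooth and superharmonic on $S$, exceeds $1$ on $\Gamma$, and satisfies $\int_{S\cap B_R}U=o(R^n)$.

By (M1) applied to $(1-U)_+$, the ratio $R^{-n}|S\cap B_R|$ converges. The limit is positive by (iii), and in particular $\inf_SU=0$. By~\eqref{E:thin}, every limit of $S/R_j$ with $R_j\to\infty$ is therefore a non-zero cone in $\mathcal S$. So it is supported on a hyperplane. By Lemma~\ref{L:follow}, the corresponding limit of $M/R_j$ has the same support.

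Apply (M1) first to $|\ell|$ on $M$, and then to $(|\ell|-s)_+$ on $S$ for $s>\sup_{M\cap B_{2r}}|\ell|$. This gives
\begin{equation}\label{E:crude}
\|\ell\|_r\le Cr^{-n}\int_{M\cap B_{3r}}|\ell|+Cr^{-n}\int_{S\cap B_{2r}}|\ell| .
\end{equation}
Hence $Y\cap B_r$ is within Hausdorff distance $o(r)$ of a flat $n$-disk of radius $r$ centered at $0$.

\smallskip
\emph{Step 2: $S$ controls the height of $M$.} We claim that for every $\eta\in(0,1)$ there is $L$ such that, for all large $r$ and all $\ell$ with $|\nabla\ell|\le2$,
\begin{equation}\label{E:height}
\|\ell\|_r\le Cr^{-n}\int_{S\cap B_{5r}}|\ell|+C\eta\|\ell\|_{5r}+L .
\end{equation}
Let $D$ be the function of Proposition~\ref{P:couple} for $N=M$ and $N'=S$. As $\lambda\to0$, it tends to zero on compact sets, because $\inf_SU=0$. We can thus choose $R_0$, and then $\lambda$, so that
\[
R_0^{-n}\int_{M\cap B_{R_0}}(1-D)\ge\lim_{R\to\infty}R^{-n}|M\cap B_R|-\eta^2 .
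\]
By (M1) applied to $1-D$, we get $\int_{M\cap B_R}D\le\eta^2R^n$ for all $R\ge R_0$.

So, outside a set of area $C\eta r^n$, every $x\in M\cap B_{3r}$ lies within $\lambda^{-1/\alpha}$ of some $y\in S$ with $U(y)<\eta$. For large $r$ we have $y\in B_{4r}$. Applying (M1) to $(|\ell|-\|\ell\|_{5r}U)_+$ on $S$ gives
\[
|\ell(y)|\le Cr^{-n}\int_{S\cap B_{5r}}|\ell|+\eta\|\ell\|_{5r}.
\]
Inserting this into~\eqref{E:crude} proves~\eqref{E:height}.

\smallskip
\emph{Step 3: the sheets of $S$ are almost harmonic.} Let $R\to\infty$. Use orthonormal coordinates $(x',z)$, possibly depending on $R$, in which $d=\|z\|_{16R}=o(R)$. Note that $d>0$ for large $R$. Let $\pi$ be the projection to $\R^n$, write $B'_r$ for balls in $\R^n$, and put
\[
\eps=\eps(R)=d/R+\mathcal E(32R)=o(1).
\]
By~\eqref{E:thin}, there is a potential of mass at most $C\eps R^{n-2}$ exceeding $1$ on $\Gamma\cap\overline{B_{16R}}$. Let $\phi$ be its cutoff.

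For $\xi$ compactly supported in $S$, we have
\[
\int\xi^2|\nabla z|^2\le4\int z^2|\nabla\xi|^2,\qquad \int\xi^2|A|^2\le C\int|\nabla z|^2|\nabla\xi|^2 .
\]
The first inequality holds because $z$ is harmonic. The second is Schoen's inequality for stable hypersurfaces~\cite[Lemma~1]{SS}. Taking $\xi$ to be $\phi$ times standard cutoffs, and using~\eqref{E:pot}, we find
\begin{equation}\label{E:tilt}
\int_{S\cap B_{6R}}\Big(\phi^2|A|^2+R^{-2}\phi^2|\nabla z|^2+|\nabla\phi|^2\Big)\le C\eps R^{n-2}.
\end{equation}
Now apply Lemma~\ref{L:cap} to $g=\min\{1,16\phi|\nabla z|^2\}$, and add twice the potential defining $\phi$. We obtain a potential of mass at most $C\eps R^{n-2}$ which, within $B_{3R}$, exceeds $1$ on $\Gamma$ and on $S\cap\{|\nabla z|^2\ge1/2\}$. Push its measures forward by $\pi$, and let $P$ be the resulting potential on $\R^n$. Since $\pi$ decreases distances, $P>1$ on the projections of these sets.

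Over $B'_{2R}\cap\{P<1\}$, the projection of $S\cap\{|z|<R\}$ is a proper local diffeomorphism. Let $w^+$ and $w^-$ be the largest and smallest heights in each fiber. Set them equal to zero where the fiber is empty or $P\ge1$. On $B'_{2R}\cap\{P<1\}$, each $w=w^\pm$ solves the minimal surface equation, with $|w|\le d$ and $|\nabla w|\le1$. We claim that there are harmonic functions $u^\pm$ on $B'_R$ with
\begin{equation}\label{E:harm}
\int_{B'_R}|w^\pm-u^\pm|\le C\eps dR^n .
\end{equation}

The Newtonian potential $P$ satisfies
\begin{equation}\label{E:P}
\int|\Delta P|+\int_{\{P<1\}}|\nabla P|^2+R^{-2}|B'_{2R}\cap\{P\ge1/8\}|\le C\eps R^{n-2}.
\end{equation}
Use the Caccioppoli inequality $\int\xi^2|\nabla w|^2\le Cd^2\int|\nabla\xi|^2$, where $\xi$ is a standard cutoff times a function of $P$ supported in $[0,3/4]$ or in $[1/8,3/4]$. The two choices give
\[
\int_{B'_R\cap\{P\le1/2\}}|\nabla w|^2\le Cd^2R^{n-2},\qquad
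\int_{B'_R\cap\{1/4\le P\le1/2\}}|\nabla w|^2\le C\eps d^2R^{n-2}.
\]
Let $\psi$ be a smooth function of $P$ equal to $1$ for $P\le1/4$ and to $0$ for $P\ge1/2$. Write the minimal surface equation as $\Delta w=\dv Z$, where $|Z|\le|\nabla w|^2$. Then
\[
\Delta(\psi w)=\dv(\psi Z)+\varrho,\qquad \varrho=\nabla\psi\cdot(2\nabla w-Z)+w\Delta\psi .
\]
On $B'_R$ we have $\int|\psi Z|\le Cd^2R^{n-2}$ and $\int|\varrho|\le C\eps dR^{n-2}$. Convolution with the fundamental solution shows that $\psi w$ differs from a harmonic function by at most $C\eps dR^n$ in $L^1(B'_R)$. With~\eqref{E:P}, this proves~\eqref{E:harm}. In particular, $|u^\pm|\le Cd$ on $B'_{R/2}$.

\smallskip
\emph{Step 4: a one-step estimate.} Fix $\theta\in(0,1/20)$. Let $l$ be an affine function on $\R^n$ with $|l|\le Cd$ on $B'_R$. We claim that, for large $R$,
\begin{equation}\label{E:step}
\|z-l\|_{\theta R}\le C\max_\pm\sup_{B'_{5\theta R}}|u^\pm-l|+\theta^2d+L .
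\end{equation}
Here and below, $C$ is independent of $\theta$, while $L$ may depend on $\theta$ but not on $R$.

By~\eqref{E:harm} and~\eqref{E:P}, outside a set $F\subset B'_R$ of measure $o(R^n)$ we have $P<1$ and $|w^\pm-u^\pm|\le\sqrt\eps\,d$. Over the complement of $F$, the heights of $S\cap B_R$ lie between $w^-$ and $w^+$. Thus~\eqref{E:step} follows from~\eqref{E:height}, with $\eta$ small, once we know that $|S\cap B_{R/2}\cap\pi^{-1}F|=o(R^n)$.

For this we use Allard's strong constancy lemma~\cite[1.(4)]{Allard}. It states that if non-negative measures $m_j$ on a ball converge weakly, and $\nabla m_j=\dv X_j+b_j$ with $X_j,b_j\to0$ in total variation, then the $m_j$ converge locally in total variation to a multiple of Lebesgue measure. Apply it to the projections of $\phi\,d\mathcal H^n$ on $S\cap(B'_R\times(-R,R))$, rescaled to unit size. Testing minimality with horizontal vector fields $\phi\,\xi(x')e_i$ gives the required identity, with $X$ controlled by $\phi|\nabla z|^2$ and $b$ by $|\nabla\phi|$. Both tend to zero after rescaling, by~\eqref{E:tilt}. Since $\int_{S\cap B_R}(1-\phi)=o(R^n)$, the claim follows.

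\smallskip
\emph{Step 5: one hyperplane works at all scales.} Let $H(r)=o(r)$ be the minimum of $\|z\|_r$ over linear functions $z$ of unit norm. In Steps 3 and 4, use optimal coordinates at radius $16R$. Put $\tau=16/\theta$ and $r=\theta R$, so that $d=H(\tau r)$.

By Step 1, the optimal hyperplane at radius $r/\tau$ is nearly horizontal for large $R$. Hence $w^+-w^-\le3H(r/\tau)$ on $B'_{r/(2\tau)}$, while $w^+-w^-\ge0$ everywhere. By~\eqref{E:harm} and the mean value property, $u^+-u^-$ is at most $3H(r/\tau)+o(d)$ at the origin, and at least $-o(d)$ on $B'_{R/2}$. The Euclidean Harnack inequality gives
\[
|u^+-u^-|\le CH(r/\tau)+o(d)\quad\text{on }B'_{R/4}.
\]
In~\eqref{E:step}, take $l$ to be the first-order Taylor polynomial of $u^-$ at $0$. Since $0\in Y$, we obtain for large $r$
\[
H(r)\le CH(r/\tau)+C\tau^{-2}H(\tau r)+L .
\]
Thus $b_k=\tau^{-k}H(\tau^k)$ tends to zero and satisfies $b_k\le C\tau^{-1}(b_{k-1}+b_{k+1})+L\tau^{-k}$ for $k>k_0$. Fix $\tau$ so large that $C\tau^{-1/2}\le1/4$. For large $K$, the sequence $a_k=b_k-K\tau^{-k/2}$ satisfies $a_{k_0}\le0$, $a_k\to0$ and $a_k\le C\tau^{-1}(a_{k-1}+a_{k+1})$. It cannot have a positive maximum. Therefore $H(r)=O(r^{1/2})$.

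By the Hausdorff closeness in Step 1, the optimal hyperplanes at radii $r$ and $2r$ make an angle $O(r^{-1/2})$. They converge, and the limiting coordinate $z$ satisfies
\begin{equation}\label{E:half}
\|z\|_r=O(r^{1/2}).
\end{equation}

\smallskip
\emph{Step 6: the height is bounded.} Use this one coordinate system for all $R=2^k$, and write $u_R^\pm$ for the functions in~\eqref{E:harm}. By~\eqref{E:energy} and~\eqref{E:half}, $\sum_k\eps(2^k)<\infty$. The functions $w^\pm$ constructed at radii $R$ and $2R$ agree on $B'_R$ wherever both projected potentials are less than $1$. Averaging over $B'_R$ and using~\eqref{E:harm} and~\eqref{E:P}, we get
\[
|u_{2R}^\pm(0)-u_R^\pm(0)|\le C\big(\eps(R)+\eps(2R)\big)\|z\|_{32R}.
\]
Choose $\theta$ anew, as a small power of $1/2$. Summing from a large initial radius gives $|u_R^\pm(0)|\le\theta\|z\|_{16R}+L$. The oscillation of $u_R^\pm$ on $B'_{5\theta R}$ is at most $C\theta\|z\|_{16R}$. So~\eqref{E:step} with $l=0$ yields
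\[
\|z\|_r\le C\tau^{-1}\|z\|_{\tau r}+L,\qquad \tau=16/\theta,
\]
for all large dyadic $r$. Take $\theta$ so small that $C\tau^{-1/2}\le1/2$, and iterate. By~\eqref{E:half} the remainder tends to zero, so $\|z\|_r\le2L$ for all large dyadic $r$. This is (c). $\Box$

\medskip
A disconnected hypersurface satisfies (b). So does a connected one with at least two ends, by Cao, Shen and Zhu~\cite{CSZ}. We obtain a higher-dimensional form of the strong halfspace theorem.

\begin{Cor}
Let $3\le n\le6$. Two disjoint, non-empty, properly embedded minimal hypersurfaces in $\R^{n+1}$ with Euclidean volume growth lie in a common slab. One such hypersurface with more than one end also lies in a slab.
\end{Cor}

\section{An example in dimension seven}

We finish by checking that Theorems~\ref{T:harnack} and~\ref{T:slab} fail for $n\ge7$, even for connected hypersurfaces. The example belongs to the invariant family classified in~\cite{ABPRS}.

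Let $\Sigma=\{(u,v)\in\R^4\times\R^4:(|u|,|v|)\in\gamma\}$, where $\gamma$ is a curve in the quadrant with polar coordinates $(r,\pi/4-\beta)$. Let $\psi$ be the angle from the radial direction to its tangent. Parametrize $\gamma$ with speed $r$. Minimality becomes
\[
(\log r)'=\cos\psi,\qquad \beta'=-\sin\psi,\qquad \psi'=6\tan2\beta\cos\psi-7\sin\psi .
\]
Start perpendicular to the diagonal, at $(\beta,\psi)=(0,-\pi/2)$. The function $\cos^32\beta\cos\psi$ has derivative $7\cos^32\beta\sin^2\psi$. Hence the solution exists for all positive time, $r$ increases to infinity, and $(\beta,\psi)\to(0,0)$.

The solution enters the region $\{\beta>0,\ \tan\psi<2\tan2\beta\}$ and cannot leave it. Indeed, $\beta'>0$ where $\beta=0$ and $\psi<0$, while on the other boundary curve
\[
(\tan\psi-2\tan2\beta)'=-24\cos\psi\tan^32\beta<0 .
\]
Thus the curve does not return to the diagonal. Together with its reflection in the diagonal, it generates a connected, properly embedded minimal hypersurface $\Sigma\subset\R^8$. This hypersurface has two ends and Euclidean volume growth, and its tangent cone at infinity is the Simons cone with multiplicity two.

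By~\cite{CSZ}, $\Sigma$ has a non-constant bounded harmonic function. So does $\Sigma\times\R^{n-7}$ for each $n\ge7$. These hypersurfaces lie in no slab, and they violate the conclusion of Corollary~\ref{C:growth}, and hence that of Theorem~\ref{T:harnack}. They also show that non-flat cones do occur in Theorem~\ref{T:cones}.

\end{document}
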